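\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\frX}{\mathfrak{X}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\frZ}{\mathfrak{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\comp}{\mathrm{comp}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{\textbf{Finitely presented three-step solvable groups with very poor compression}}
\author{Claude}
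\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For every $\eps>0$ we construct a finitely presented three-step solvable group all of whose Lipschitz maps into $L_p$, $1\leq p<\infty$, have compression $\mathrm{O}((\log r)^\eps)$. These groups also have compression exponent zero into every Banach space of nontrivial type. This strengthens a theorem of Austin, who found finitely generated four-step solvable groups with $L_p$-compression exponent zero. The derived length is optimal, and so is the rate for $L_p$ among groups of that derived length.
\end{abstract}

\parskip 0pt

\tableofcontents

\parskip 7pt

\section{Introduction}

Let $G$ be an infinite finitely generated group with a left-invariant word metric $\rho$, and let $\frX$ be a Banach space. The \textbf{compression} of a Lipschitz map $f:G\to\frX$ is the function
\[\comp_f(r) := \inf\{\|f(g)-f(h)\|:\ \rho(g,h)\geq r\}.\]
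The \textbf{compression exponent} $\alpha^\ast_\frX(G)$ of Guentner and Kaminker~\cite{GK} is the supremum of the $\alpha\geq 0$ such that some Lipschitz $f$ has $\comp_f(r)\gtrsim r^\alpha$ for $r\geq 1$. It does not depend on the generating set. For $\frX=L_p$ it is denoted by $\alpha_p^\ast(G)$.

Arzhantseva, Guba and Sapir~\cite{AGS} asked whether an amenable group can have $\alpha_2^\ast(G)=0$. Austin~\cite{Aus} showed that it can. He constructed finitely generated amenable groups, the simplest of them four-step solvable, with $\alpha_p^\ast(G)=0$ for all $p\in[1,\infty)$. He also asked whether amenable groups always embed into $L_p$ with compression at least $\log r$.

Olshanskii and Osin~\cite{OO} answered this last question negatively, by finding finitely generated elementary amenable groups with arbitrarily slow compression into all uniformly convex spaces. Bartholdi and Erschler~\cite{BE} found groups of intermediate growth with arbitrarily poor compression, and Brieussel and Zheng~\cite{BZ} showed that the $L_p$-compression of an elementary amenable group can be prescribed almost exactly. The examples with arbitrarily poor compression are built from expanders and are not solvable. The methods of~\cite{OO} and~\cite{BZ} also produce solvable groups. However, the embedding theorem of~\cite{OO} adds several steps to the derived series, and the three-step solvable groups of~\cite{BZ} have $\alpha_2^\ast\geq 2/3$. Moreover, all these constructions insert their obstructions separately at infinitely many scales, and none of them provides a finite presentation. We know of no earlier proof that compression exponent zero occurs for a three-step solvable group, or for a finitely presented amenable group.

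Here we obtain both at once.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a finitely presented three-step solvable group $G$ with the following properties.
\begin{enumerate}
\item If $1\leq p<\infty$, then every $1$-Lipschitz map $f:G\to L_p$ satisfies
\[\comp_f(r)\lesssim_{G,p}(\log r)^\eps\quad\quad\forall r\geq 2.\]
\item If $\frX$ has nontrivial type, then there is $C=C(G,\frX)$ such that every $1$-Lipschitz map $f:G\to\frX$ satisfies
\[\comp_f(r)\leq e^{C\sqrt{\log r}}\quad\quad\forall r\geq 2.\]
\end{enumerate}
In particular, $G$ has compression exponent zero into $L_1$ and into every Banach space of nontrivial type, and so into every uniformly convex space.
\end{thm}

Thus Austin's question about logarithmic compression has a negative answer even among finitely presented three-step solvable groups. The next result shows that `three-step' cannot be replaced by `two-step', and that no single three-step solvable group satisfies part 1 for all $\eps$. Its proof is a standard use of almost invariant measures, as in Tessera~\cite{Tes}, and the statement may be known to experts. We write $\log^{(k)}$ for the $k$-fold iterated logarithm, with $\log^{(0)}r=r$.

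\begin{thm}\label{thm:lower}
Let $\Gamma$ be an infinite finitely generated solvable group of derived length at most $\ell$, where $\ell\geq 2$. Then there is $c>0$ such that for each $p\in[1,\infty)$ some Lipschitz injection $f:\Gamma\to L_p$ has $\comp_f(1)>0$ and
\[\comp_f(r)\geq(\log^{(\ell-2)}r)^c\]
for all large $r$. In particular, if $\Gamma$ is metabelian then $\alpha_p^\ast(\Gamma)>0$.
\end{thm}

Our construction shows that the constant $c$ cannot be made uniform when $\ell=2$ either.

\begin{thm}\label{thm:metab}
For every $\eps>0$ there is a finitely presented metabelian group $\Gamma$ such that $0<\alpha_p^\ast(\Gamma)\leq\eps$ for all $p\in[1,\infty)$.
\end{thm}

The class of targets in Theorem~\ref{thm:main} cannot be enlarged to all spaces of finite cotype. Indeed, Cheng and Liu~\cite{CL} have recently shown that for any metric $\rho$ and any $0<\alpha<1$ the metric $\rho^\alpha$ embeds isometrically into such a space.

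Here is an outline of the proof of Theorem~\ref{thm:main}. As in~\cite{ADS} and~\cite{Aus}, compression is bounded by finding large, badly embeddable finite subsets. As in~\cite{Aus}, ours are vector spaces over a finite field whose geometry is governed by a linear code, an idea that goes back to Khot and Naor~\cite{KN}. The difference is that all our codes come from one algebraic structure.

To a vector space $W$ we attach a metabelian group $L(W)=M(W)\rtimes Q(W)$. Here $M(W)$ is the even exterior algebra of $W$, and $Q(W)$ is the group of units of the form $\exp\omega$ with $\omega\in\Lambda^2W\oplus\Lambda^4W$. Our examples are
\[G=L(A)\rtimes T,\]
where $A$ is a polynomial ring in $d$ variables with finitely many elements inverted, and $T$ is a free abelian group acting on $A$ by multiplication.

Let $W\leq A$ consist of the polynomials of degree less than $n$ in each variable. The Frobenius map shows that certain elements of length at most $n$ generate a space containing $\Lambda^2W$, with fairly good expansion. In turn, the vectors $\exp\omega$ with $\omega\in\Lambda^2W$ are conjugates of a single generator of $G$, and they form an expanding generating set of $M(W)$. Together these facts force a $1$-Lipschitz map into $L_p$ to collapse $M(W)$, on average, to size $\mathrm{O}(n^2)$, although $M(W)$ has dimension $2^{n^d-1}$. The use of orbits to carry expansion up a tower of semidirect products is due, for finite groups, to Alon, Lubotzky and Wigderson~\cite{ALW} and Meshulam and Wigderson~\cite{MW}. For targets of nontrivial type we use tensor products inside $M(W)$ instead, with an argument modelled on one of Lafforgue~\cite{Laf}.

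Finite presentability rests on the fact that $L(W)$ has a presentation in which each relation involves at most eight basis vectors of $W$. The summand $\Lambda^4W$ is included for this purpose alone. Once eight linear polynomials in each variable have been inverted, a pigeonhole argument derives all relations from finitely many $T$-orbits of them. This descends from Baumslag's trick for metabelian groups~\cite{Bau} and its development by Bieri and Strebel~\cite{BS}. A different finitely presented amenable group with exponentially many commuting subgroups within polynomial distance has been constructed by Douglas and Mghirbi~\cite{DM} in their study of sofic profile. Theirs is built on Houghton's group and is not solvable.

\section{Background and generalities}

\subsection{Metric spaces and Banach spaces}

Generating sets $S$ are finite, symmetric and contain the identity. We write $|g|$ for word length, so that $\rho(g,h)=|g^{-1}h|$. The notation $a\lesssim_B b$ means that $a\leq Cb$ for a constant $C$ depending only on $B$. Banach spaces are real. Finite sets carry their uniform probability measures, and averages $\sfE$ and $L_p$-norms over them refer to those measures.

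A Banach space $\frX$ has \textbf{nontrivial type} if there are $\gamma\in(1,2]$ and $C$ such that
\[\Big(\sfE\Big\|\sum_{i=1}^a\eps_ix_i\Big\|^2\Big)^{1/2}\leq C\Big(\sum_{i=1}^a\|x_i\|^\gamma\Big)^{1/\gamma}\]
for all $a$ and all $x_1,\ldots,x_a\in\frX$, where the $\eps_i$ are independent random signs. By H\"older's inequality there is then a sequence $\tau_a\to 0$ such that
\begin{equation}\label{eq:type}
\sfE\Big\|\frac1a\sum_{i=1}^a\eps_ix_i\Big\|^2\leq\tau_a^2\cdot\frac1a\sum_{i=1}^a\|x_i\|^2.
\end{equation}
We will use only~(\ref{eq:type}). It passes, with the same sequence $(\tau_a)$, to $L_2(K;\frX)$ for every finite set $K$.

\subsection{Groups}

Throughout, $\bbF$ is the field with $11$ elements. We need an odd prime field with at least eight elements, and this is the smallest. Vector spaces other than Banach spaces are over $\bbF$, and may have infinite dimension unless we say otherwise.

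For a vector space $W$ let
\[M(W):=\bigoplus_{k\geq0}\Lambda^{2k}W.\]
This is a commutative algebra, whose product we write by juxtaposition. Given a totally ordered basis $B$ of $W$ and a finite set $I\subseteq B$, let $x_I$ be the exterior product of the members of $I$ in increasing order. The $x_I$ with $|I|$ even form a basis of $M(W)$. The product $x_Ix_{I'}$ is zero if $I$ meets $I'$, and is $\pm x_{I\cup I'}$ otherwise. For $\omega=\sum_Ic_Ix_I\in\Lambda^2W\oplus\Lambda^4W$ define
\begin{equation}\label{eq:exp}
\exp\omega:=\prod_I(1+c_Ix_I).
\end{equation}

\begin{lem}\label{lem:exp}
The map $\exp$ does not depend on the basis, and it commutes with the maps induced by any linear map $W\to W'$. It is an injective homomorphism from $\Lambda^2W\oplus\Lambda^4W$ to the group of units of $M(W)$. Moreover $\exp(v\wedge w)=1+v\wedge w$ for $v,w\in W$, and $\exp(\Lambda^2W)$ spans $M(W)$.
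\end{lem}

\textbf{Proof}\quad Fix bases of $W$ and $W'$, and lift the coefficients of $\omega$ and of the linear map to integers, lifting $0$ to $0$. Over $\bbQ$ the product~(\ref{eq:exp}) equals $\sum_k\omega^k/k!$, because the $x_I$ commute and have square zero. Hence it commutes with the induced homomorphism of exterior algebras. This is an identity between elements with integer coefficients, so it may be reduced modulo $11$. Applied to the identity map, it gives independence of the basis.

The homomorphism property follows from $x_I^2=0$. Injectivity holds because $\omega$ and $\exp\omega-1$ have the same lowest-degree nonzero component. If $v\wedge w\neq0$, compute $\exp(v\wedge w)$ in a basis containing $v$ and $w$. Finally, the span of $\exp(\Lambda^2W)$ is a unital subalgebra containing every $v\wedge w$, so it is $M(W)$. \qed

\begin{dfn}
Let $Q(W):=\exp(\Lambda^2W\oplus\Lambda^4W)$, and let $L(W):=M(W)\rtimes Q(W)$ with the product
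\[(m,q)(m',q'):=(m+qm',qq').\]
\end{dfn}

The group $L(W)$ is metabelian, and is finite if $W$ has finite dimension. We have
\begin{equation}\label{eq:conj}
(0,q)(c,1)(0,q)^{-1}=(cq,1)\quad\quad\forall c\in\bbF,\ q\in Q(W).
\end{equation}
Since $Q(W)$ spans $M(W)$, it follows that $L(W)$ is generated by $Q(W)$ and the single element $(1,1)$.

By Lemma~\ref{lem:exp}, an injective linear map $W\to W'$ induces an injective homomorphism $L(W)\to L(W')$, and $L$ carries directed unions of subspaces to directed unions of subgroups. In particular, a linear action of a group $T$ on $W$ induces an action $l\mapsto t\cdot l$ on $L(W)$. If $T$ is abelian then $L(W)\rtimes T$ is solvable of derived length at most three.

\section{Using expansion to bound compression}

In this section $G$ is an infinite group with generating set $S$, the map $f:G\to\frX$ is $1$-Lipschitz, $K\leq G$ is a finite subgroup and $1\leq p<\infty$. Let $\pi$ be the isometric representation of $K$ on $L_p(K;\frX)$ given by $(\pi(g)h)(x)=h(xg)$. For $g\in K$ define the \textbf{mean displacement}
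\[\Delta(g):=\|\pi(g)f-f\|_{L_p(K;\frX)}=\big(\sfE_{x\in K}\|f(xg)-f(x)\|^p\big)^{1/p}.\]
It satisfies
\[\Delta(gh)\leq\Delta(g)+\Delta(h),\quad\quad\Delta(g^{-1})=\Delta(g),\quad\quad\comp_f(|g|)\leq\Delta(g)\leq|g|.\]

\begin{lem}\label{lem:obs}
For any subgroup $E\leq K$ we have
\[\comp_f\Big(\frac{\log|E|}{\log|S|}\Big)\leq\max_{g\in E}\Delta(g).\]
\end{lem}

\textbf{Proof}\quad A ball of radius $R$ has at most $|S|^R$ elements, so some $g\in E$ has $|g|\geq\log|E|/\log|S|$. \qed

We need ways of bounding $\Delta$ on all of $E$ by its values on a generating set. For Lebesgue targets we use the familiar relation between linear codes and expansion in abelian groups (see~\cite{AR,KN}).

\begin{dfn}
A random vector $s$ in a finite-dimensional vector space $E$ is \textbf{$\delta$-spread}, where $0<\delta\leq 1$, if $\sfP(\nu(s)\neq0)\geq\delta$ for every nonzero linear functional $\nu:E\to\bbF$.
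\end{dfn}

\begin{lem}\label{lem:spread}
Suppose that $\frX=L_p$, that $E\leq K$ is the additive group of a vector space, and that $s$ is $\delta$-spread in $E$. If $\Delta(cs)\leq D$ for all $c\in\bbF$ and all values of $s$, then $\Delta(g)\lesssim_pD/\delta$ for all $g\in E$.
\end{lem}

\textbf{Proof}\quad Let $c\in\bbF$ be uniform and independent of $s$. Put $\A:=\sfE\,\pi(cs)$ and $\Pi:=\sfE_{g\in E}\pi(g)$, and let these act at first on scalar functions on $K$. Decompose the complex space $L_2(K)$ according to the characters $e^{2\pi i\nu(\cdot)/11}$ of $E$. On the component indexed by $\nu$ the operator $\A$ is multiplication by $\sfP(\nu(s)=0)$, which lies in $[0,1-\delta]$ if $\nu\neq0$. The operator $\Pi$ is the projection onto the component with $\nu=0$.

Suppose that $p>1$. The operator $\A^j-\Pi$ has norm at most $e^{-\delta j}$ on $L_2(K)$, and at most $2$ on $L_1(K)$ and $L_\infty(K)$. By the Riesz--Thorin theorem it has norm at most $1/2$ on $L_p(K)$ for some $j\lesssim_p1/\delta$. By Fubini's theorem the same holds on $L_p(K;L_p)$. Since
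\[f-\Pi f=(f-\A^jf)+(\A^j-\Pi)(f-\Pi f),\]
every $g\in E$ satisfies
\[\Delta(g)\leq2\|f-\Pi f\|\leq4\|f-\A^jf\|\leq4j\|f-\A f\|\leq4jD.\]

Now suppose that $p=1$. For a real function $h$ on $K$ and $g\in E$, the decomposition above gives
\[\|\pi(g)h-h\|_2^2\leq4\|h-\Pi h\|_2^2\leq\frac4\delta\langle h-\A h,h\rangle=\frac2\delta\,\sfE\|\pi(cs)h-h\|_2^2.\]
Apply this to the indicator function of $\{h>\lambda\}$ and integrate over $\lambda$. The result is
\[\|\pi(g)h-h\|_1\leq\frac2\delta\,\sfE\|\pi(cs)h-h\|_1,\]
and Fubini's theorem gives $\Delta(g)\leq2D/\delta$. \qed

The next lemma supplies a code of exponentially large dimension.

\begin{lem}\label{lem:spinor}
If $W$ has finite dimension and $\omega$ is uniform in $\Lambda^2W$, then $\exp\omega$ is $\frac12$-spread in $M(W)$.
\end{lem}

\textbf{Proof}\quad Let $\nu$ be a nonzero functional on $M(W)$, let
\[\Sigma:=\{\omega\in\Lambda^2W:\ \nu(\exp\omega)\neq0\},\]
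and let $\alpha$ be the density of $\Sigma$. By Lemma~\ref{lem:exp} we have $\alpha>0$. Choose $\omega\in\Lambda^2W$ and $v,w\in W$ uniformly and independently, and put
\[\beta:=\sfP(\omega\in\Sigma\ \hbox{and}\ \omega+v\wedge w\in\Sigma).\]

For fixed $\omega$, $v$ and $w$ the function
\[c\mapsto\nu\big(\exp(\omega+cv\wedge w)\big)=\nu\big((1+cv\wedge w)\exp\omega\big)\]
is affine. If $\omega\in\Sigma$, it therefore vanishes at no more than one of the ten nonzero values of $c$. For each of those values $cv\wedge w$ has the same law as $v\wedge w$, so $\beta\geq\frac9{10}\alpha$.

On the other hand, a nontrivial character of $\Lambda^2W$ corresponds to a nonzero alternating form $b$ on $W$, and
\[\sfE\,e^{2\pi ib(v,w)/11}=\sfP\big(b(v,\cdot)=0\big)\leq\frac1{11}.\]
Parseval's identity gives $\beta\leq\alpha^2+\alpha/11$. Hence $\alpha\geq\frac9{10}-\frac1{11}>\frac12$. \qed

For targets of nontrivial type we will prove a substitute for Lemma~\ref{lem:spread} in which the generators are the elementary tensors in a tensor product. The first step turns a small gain from type into exponential decay by submultiplicativity, as in Lafforgue's use of the fast Fourier transform~\cite{Laf}. For a vector space $V$, $\xi\in\bbF^a$ and $g\in V^a$, write $\xi\cdot g:=\sum_i\xi_ig_i\in V$.

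\begin{lem}\label{lem:decay}
Let $\frZ$ be a Banach space satisfying~(\ref{eq:type}). There are $C$ and $\theta<1$, depending only on $(\tau_a)$, with the following property. If $V$ has finite dimension and $\sigma$ is an isometric linear representation of $V$ on $\frZ$ with $\sfE_v\sigma(v)=0$, then
\[\Big(\sfE_{g\in V^a}\big\|\sfE_{\xi\in\bbF^a}\sigma(\xi\cdot g)\Phi(\xi)\big\|^2\Big)^{1/2}\leq C\theta^a\|\Phi\|_{L_2(\bbF^a;\frZ)}\]
for all $a\geq0$ and all $\Phi:\bbF^a\to\frZ$.
\end{lem}

\textbf{Proof}\quad Let $\eta_a\leq1$ be the best constant that can replace $C\theta^a$. The inner average in dimension $a+b$ can be written as
\[\sfE_{\xi\in\bbF^a}\,\sigma(\xi\cdot g)\Big(\sfE_{\xi'\in\bbF^b}\,\sigma(\xi'\cdot g')\Phi(\xi,\xi')\Big).\]
Applying the inequality first in $g$ for fixed $g'$, and then in $g'$ for fixed $\xi$, shows that $\eta_{a+b}\leq\eta_a\eta_b$. It is therefore enough to find some $a$, depending only on $(\tau_a)$, with $\eta_a\leq1/2$.

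Let $\xi^1,\ldots,\xi^a$ be a uniformly random basis of $\bbF^a$. Each $\xi^i$ is uniform among the nonzero vectors, so
\[\sfE_\xi\,\sigma(\xi\cdot g)\Phi(\xi)=11^{-a}\Phi(0)+(1-11^{-a})\,\sfE_{\xi^1,\ldots,\xi^a}\frac1a\sum_{i=1}^a\sigma(\xi^i\cdot g)\Phi(\xi^i).\]
For a fixed basis and uniform $g$, the vectors $\xi^i\cdot g$ are independent and uniform in $V$. The summands on the right are thus independent with mean zero. By symmetrization and~(\ref{eq:type}),
\[\Big(\sfE_g\Big\|\frac1a\sum_{i=1}^a\sigma(\xi^i\cdot g)\Phi(\xi^i)\Big\|^2\Big)^{1/2}\leq2\tau_a\Big(\frac1a\sum_{i=1}^a\|\Phi(\xi^i)\|^2\Big)^{1/2}.\]
Averaging over bases and using the Cauchy--Schwarz inequality gives $\eta_a\leq11^{-a/2}+2\tau_a$, which tends to zero. \qed

\begin{prop}\label{prop:tensor}
Let $\frY$ be a Banach space satisfying~(\ref{eq:type}). There is $\kappa\geq1$, depending only on $(\tau_a)$, with the following property. If $V_1,\ldots,V_k$ have finite dimension, $\pi$ is an isometric linear representation of the additive group $V_1\otimes\cdots\otimes V_k$ on $\frY$, and $y\in\frY$, then
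\[\max_{g\in V_1\otimes\cdots\otimes V_k}\|\pi(g)y-y\|\leq\kappa^{k-1}\max_{v_i\in V_i}\|\pi(v_1\otimes\cdots\otimes v_k)y-y\|.\]
\end{prop}

\textbf{Proof}\quad It suffices to treat a product $U\otimes V$ of two factors. The general case then follows by induction, applied to the representations $g\mapsto\pi(v_1\otimes g)$ of $V_2\otimes\cdots\otimes V_k$.

Let $D$ be the maximum over elementary tensors. For a subspace $H\leq U$ let $\Pi_H$ be the average of $\pi$ over $H\otimes V$, and put
\[b_a:=\max_{\dim H=a}\|y-\Pi_Hy\|.\]
Each member of $H\otimes V$ is a sum of $\dim H$ elementary tensors, so $b_a\leq aD$.

Let $\dim H=a+1$, and choose coordinates $h_0,\ldots,h_a$ on $H$. These identify $H\otimes V$ with $V\times V^a$. For $\xi\in\bbF^a$ let $H_\xi\leq H$ be the hyperplane $h_0+\sum_i\xi_ih_i=0$, so that
\[H_\xi\otimes V=\{(v,g)\in V\times V^a:\ v+\xi\cdot g=0\}.\]
Put
\[y':=y-\Pi_Hy,\quad\quad\Phi(\xi):=\Pi_{H_\xi}y',\quad\quad\sigma(v):=\pi(v,0),\]
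and let $\frZ\leq\frY$ be the kernel of $\sfE_v\sigma(v)$. Since $\sfE_v\sigma(v)\Pi_{H_\xi}=\Pi_H$ and $\Pi_Hy'=0$, each $\Phi(\xi)$ lies in $\frZ$. Since $\Phi(\xi)$ is fixed by $H_\xi\otimes V$, we have $\sigma(\xi\cdot g)\Phi(\xi)=\pi(0,g)\Phi(\xi)$. The operator $\pi(0,g)$ is an isometry that does not depend on $\xi$, so Lemma~\ref{lem:decay} gives
\[\|\sfE_\xi\Phi(\xi)\|\leq C\theta^a\|y'\|\leq C\theta^a(a+1)D.\]
Now $y'=\sfE_\xi(y-\Pi_{H_\xi}y)+\sfE_\xi\Phi(\xi)$, and therefore
\[b_{a+1}\leq b_a+C\theta^a(a+1)D.\]
Summing from $b_0=0$, we obtain for every $g\in U\otimes V$ that
\[\|\pi(g)y-y\|\leq2\|y-\Pi_Uy\|\leq2C(1-\theta)^{-2}D.\]
\qed

The following statement lists what we need from the construction.

\begin{thm}\label{thm:main2}
For every $d\geq1$ there are a vector space $A$ and a linear action on it of a nontrivial finitely generated free abelian group $T$ such that $G:=L(A)\rtimes T$ is finitely presented, and has a generating set $S\supseteq\{(c,1):c\in\bbF\}$ with the following property. For each $n=11^j$, $j\geq1$, there are
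\begin{itemize}
\item subspaces $P_n\leq P_{2n}\leq A$ of dimensions $n^d$ and $(2n)^d$,
\item a subspace $E_n$ with $\Lambda^2P_n\leq E_n\leq\Lambda^2P_{2n}$, and
\item a $\frac1{2n}$-spread random vector $s$ in $E_n$ such that $|(0,\exp(cs))|\leq n$ for all $c\in\bbF$ and all values of $s$.
\end{itemize}
\end{thm}

\textbf{Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:main2}}\quad Take $d\geq2/\eps$. The resulting group $G$ is finitely presented and has derived length at most three. (The length is exactly three, by part 1 and Theorem~\ref{thm:lower}.) In both parts we use $K:=L(P_{2n})$, and $c_0>0$ denotes a constant depending only on $S$.

\quad\textbf{1.}\quad Apply Lemma~\ref{lem:spread} to the copy $\{(0,\exp\omega):\omega\in E_n\}$ of $E_n$. It gives $\Delta((0,\exp\omega))\lesssim_pn^2$ for all $\omega\in\Lambda^2P_n$. By~(\ref{eq:conj}),
\[\Delta((c\exp\omega,1))\leq2\Delta((0,\exp\omega))+1\lesssim_pn^2\quad\quad\forall c\in\bbF,\ \omega\in\Lambda^2P_n.\]
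Lemma~\ref{lem:spinor} and a second use of Lemma~\ref{lem:spread} now show that $\Delta\lesssim_pn^2$ on all of $M(P_n)$. This space has dimension $2^{n^d-1}$, so Lemma~\ref{lem:obs} gives
\[\comp_f(c_02^{n^d})\lesssim_pn^2.\]
Given $r\geq2$, take the least $n=11^j$ with $j\geq 1$ and $c_02^{n^d}\geq r$. Then $n\lesssim_G(\log r)^{1/d}$, and part 1 follows because $\comp_f$ is non-decreasing.

\quad\textbf{2.}\quad Define $\Delta$ using $p=2$. The values of $s$ span $E_n$, so each $\omega\in E_n$ is a linear combination of at most $\dim E_n\leq(2n)^{2d}$ of them. With~(\ref{eq:conj}) this gives
\begin{equation}\label{eq:length}
|(\pm\exp\omega,1)|\leq3n(2n)^{2d}\quad\quad\forall\omega\in\Lambda^2P_n.
\end{equation}
Let $k\geq1$ and $n:=11^k$. Since $\dim P_n\geq k(2^k+1)$, we can choose linearly independent vectors $y_i$, $w_{i,l}$ in $P_n$ for $1\leq i\leq k$ and $1\leq l\leq2^k$. Let
\[V_i:=y_i\wedge\spn\{w_{i,l}:\ l\leq2^k\}\leq\Lambda^2P_n.\]
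Multiplication embeds $V_1\otimes\cdots\otimes V_k$ into $M(P_n)$ as a subspace $E$ of dimension $2^{k^2}$. For $v_i\in V_i$, Lemma~\ref{lem:exp} gives
\[v_1v_2\cdots v_k=\prod_{i=1}^k(\exp v_i-1)=\sum_{J\subseteq\{1,\ldots,k\}}(-1)^{k-|J|}\exp\Big(\sum_{i\in J}v_i\Big).\]
By~(\ref{eq:length}), elementary tensors therefore have word length at most $C_1^k$, where $C_1$ depends only on $d$. Proposition~\ref{prop:tensor} with $\frY=L_2(K;\frX)$ and $y=f|_K$ shows that $\Delta\leq(\kappa C_1)^k$ on $E$. By Lemma~\ref{lem:obs},
\[\comp_f(c_02^{k^2})\leq(\kappa C_1)^k.\]
Given $r\geq 2$, the least $k\geq 1$ with $c_02^{k^2}\geq r$ satisfies $k\lesssim_G\sqrt{\log r}$, and part 2 follows. \qed

\textbf{Proof of Theorem~\ref{thm:metab} from Theorems~\ref{thm:main2} and~\ref{thm:lower}}\quad By~(\ref{eq:conj}), $M(A)$ is the normal closure in $G$ of $(1,1)$. So the metabelian group $\Gamma:=G/M(A)=Q(A)\rtimes T$ is finitely presented. Equip it with the image of $S$. The copy of $E_n$ maps injectively into $\Gamma$, word lengths do not increase, and $\dim E_n\geq\binom{n^d}2$. Lemmas~\ref{lem:spread} and~\ref{lem:obs}, with $K$ equal to this copy, give $\comp_f(c_0n^{2d})\lesssim_pn^2$ for every $1$-Lipschitz $f:\Gamma\to L_p$. Hence $\alpha_p^\ast(\Gamma)\leq1/d$. Positivity comes from Theorem~\ref{thm:lower}. \qed

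\section{Construction of the examples}

Fix $d\geq1$. Let $P_n\subseteq\bbF[z_1,\ldots,z_d]$ be the space of polynomials of degree less than $n$ in each variable, and let
\[A:=\bbF[z_1,\ldots,z_d]\big[\,g^{-1}:\ g\in P_{21}\setminus\{0\}\,\big].\]
Let $T$ be the free abelian group with one basis element for each $g\in P_{21}\setminus\{0\}$, and let that element act on $A$ as multiplication by $g$. In this section we show that $G:=L(A)\rtimes T$ satisfies Theorem~\ref{thm:main2}. Note that in forming $L(A)$ we regard $A$ only as a vector space over $\bbF$.

\subsection{A presentation by local relations}

Let $W$ be a vector space with a totally ordered basis $B$. For $J\subseteq B$ write $M_J$, $Q_J$ and $L_J$ for $M(\spn\,J)$, $Q(\spn\,J)$ and $L(\spn\,J)$.

\begin{prop}\label{prop:local}
The subgroups $L_J$ with $|J|\leq8$ generate $L(W)$. Suppose that $\Gamma$ is a group and that $\varphi_J:L_J\to\Gamma$, for $|J|\leq8$, are homomorphisms such that $\varphi_J$ extends $\varphi_I$ whenever $I\subseteq J$. Then there is a homomorphism $L(W)\to\Gamma$ extending all of them.
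\end{prop}

\textbf{Proof}\quad The group $Q:=Q(W)$ is an elementary abelian $11$-group with basis
\[u_I:=1+x_I,\quad\quad I\subseteq B,\ |I|\in\{2,4\}.\]
Together with $(1,1)\in L_\emptyset$ these elements generate $L(W)$, which proves the first assertion.

Any two of the $u_I$ lie in a common $Q_J$ with $|J|\leq8$. Their images in $\Gamma$ therefore commute and have order dividing $11$. So there is a homomorphism $\psi:Q\to\Gamma$ that agrees with each $\varphi_J$ on $Q_J$. Put
\[a:=\varphi_\emptyset((1,1)),\quad\quad a_q:=\psi(q)a\psi(q)^{-1}\quad\hbox{for }q\in Q.\]
Then $a^{11}=e$, and by~(\ref{eq:conj}) we have $a_q=\varphi_J((q,1))$ whenever $q\in Q_J$ and $|J|\leq8$.

By a \textbf{local identity} we mean an identity $u=\sum_ic_iv_i$ in $M(W)$, with $c_i\in\bbF$, in which $u$ and all the $v_i$ lie in a single $Q_J$ with $|J|\leq8$. Applying $\varphi_J$ and then conjugating by $\psi(q)$ turns a local identity into the relations
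\begin{equation}\label{eq:local}
a_{qu}=\prod_ia_{qv_i}^{c_i}\quad\quad\forall q\in Q.
\end{equation}

The main point is to show that the $a_q$ commute with one another. Let
\[Z:=\{q\in Q:\ a_q\hbox{ commutes with }a\}.\]
This set has three properties.
\begin{itemize}
\item[(a)] It contains $Q_J$ when $|J|\leq8$, because $\varphi_J(M_J)$ is abelian.
\item[(b)] If $q\in Z$ then $q^{-1}\in Z$, as one sees by conjugating by $\psi(q)^{-1}$.
\item[(c)] If $u=\sum_ic_iv_i$ is a local identity, $q\in Q$ and $qv_i\in Z$ for all $i$, then $qu\in Z$, by~(\ref{eq:local}).
\end{itemize}
In Steps (i) and (ii) we deduce that $Z=Q$.

\quad\textbf{Step (i)}\quad A \textbf{matching} is a finite family $\F$ of pairwise disjoint two-element subsets of $B$. We show by induction on $|\F|$ that the subgroup $Q^\F:=\langle u_I:I\in\F\rangle$ lies in $Z$. If $|\F|\leq1$ this follows from (a).

Otherwise write $\F=\F'\sqcup\{I,I'\}$, and put $x:=x_I$ and $y:=x_{I'}$. The element
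\[w:=1+x+y=(1+x)(1+y)(1-xy)\]
lies in $Q_{I\cup I'}$. This is where we need $\Lambda^4W$. We have
\[w=u_I+u_{I'}-1\quad\quad\hbox{and}\quad\quad w^{-1}=1-x-y+2xy.\]
Let $q\in Q^{\F'}$. By the inductive hypothesis $Z$ contains $q^{-1}$, $q^{-1}u_I$ and $q^{-1}u_{I'}$. By (c) it contains $q^{-1}w$, and so by (b) it contains $qw^{-1}$. By the inductive hypothesis it also contains $q$, $qu_I$ and $qu_{I'}$.

Since $2\neq0$ in $\bbF$, the four elements $1$, $u_I$, $u_{I'}$, $w^{-1}$ span the algebra $\spn\{1,x,y,xy\}$. Every $u\in\langle u_I,u_{I'}\rangle$ is thus expressed in terms of these four by a local identity, and (c) gives $qu\in Z$. Hence $Q^\F\subseteq Z$.

\quad\textbf{Step (ii)}\quad Next, any product of elements $u_I$ with $|I|=2$, repetitions allowed, lies in $Z$. We argue by induction on the number of factors. If the index sets of the factors are pairwise disjoint, Step (i) applies. Otherwise two factors $u_I$, $u_{I'}$ have $I\cap I'\neq\emptyset$. Then the local identity
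\[u_Iu_{I'}=u_I+u_{I'}-1\]
and (c) reduce the claim to three shorter products.

Finally, any element of $Q$ is a product of elements $u_I$ with $|I|\in\{2,4\}$, and we argue by induction on the number of factors with $|I|=4$. By Lemma~\ref{lem:exp}, such a factor is a linear combination of products of the $u_{I'}$ with $I'\subseteq I$ and $|I'|=2$. This is a local identity, so (c) completes the induction. Hence $Z=Q$.

\quad\textbf{Step (iii)}\quad Conjugating by $\psi(Q)$ shows that all the $a_q$ commute. So $[q]\mapsto a_q$ extends to a homomorphism $\mu$ from the additive group of the group algebra $\bbF[Q]$ to $\Gamma$, and
\[\mu([q]\zeta)=\psi(q)\mu(\zeta)\psi(q)^{-1}\quad\quad\forall q\in Q,\ \zeta\in\bbF[Q].\]
For $|J|\leq8$, the restriction of $\mu$ to $\bbF[Q_J]$ factors through the natural map $\bbF[Q_J]\to M_J$. Therefore $\mu$ is trivial on the ideal $\I$ generated by the kernels of all these maps.

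We claim that the natural surjection $\bbF[Q]/\I\to M(W)$ is an isomorphism. The algebra $\bbF[Q]/\I$ is generated by the classes $y_I$ of the elements $[u_I]-[1]$, and $y_I$ maps to $x_I$. If $|I|=|I'|=2$, the definition of $\I$ gives
\[y_Iy_{I'}=0\quad\hbox{if }I\cap I'\neq\emptyset,\quad\quad y_Iy_{I'}=\pm y_{I\cup I'}\quad\hbox{otherwise.}\]
So $\bbF[Q]/\I$ is spanned by the products $\prod_{I\in\F}y_I$ over matchings $\F$. Such a product changes at most by a sign if two members of $\F$ are replaced by two other pairs with the same union. Any two matchings with the same union are connected by moves of this kind. Hence $\bbF[Q]/\I$ has a spanning set with one element for each finite set $J\subseteq B$ of even size, and that element maps to $\pm x_J$. These images are linearly independent, which proves the claim.

Thus $\mu$ descends to $M(W)$, and $(m,q)\mapsto\mu(m)\psi(q)$ is a homomorphism $L(W)\to\Gamma$. It agrees with $\varphi_J$ on $Q_J$ and on $(1,1)$, and so on all of $L_J$. \qed

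\subsection{Finite presentability}

We adjoin the variables one at a time. For a single variable $z$ put $t_i:=z-i$ for $1\leq i\leq8$, and let
\[A_1:=\bbF[z][t_1^{-1},\ldots,t_8^{-1}],\quad\quad T_1:=\langle t_1,\ldots,t_8\rangle\cong\bbZ^8.\]
For any vector space $U$, the group $T_1$ acts on $U\otimes A_1$ by multiplication in the second factor. Write $U_n:=U\otimes\{g\in\bbF[z]:\deg g<n\}$. Then $U_8$ contains $U_7$ and each $t_iU_7$.

\begin{prop}\label{prop:onevar}
Let $\Gamma$ be the quotient of the free product $L(U_8)\ast T_1$ by the relations
\begin{equation}\label{eq:rels}
t_ilt_i^{-1}=t_i\cdot l\quad\quad\forall l\in L(U_7),\ 1\leq i\leq8.
\end{equation}
Then the natural homomorphism $\Gamma\to L(U\otimes A_1)\rtimes T_1$ is an isomorphism.
\end{prop}

\textbf{Proof}\quad For $\ba=(a_0,\ldots,a_8)\in\bbZ^9$ put $\deg\ba:=a_0+\cdots+a_8$. When $\deg\ba\geq7$ let
\[W_\ba:=U\otimes\big\{g\,t_1^{-a_1}\cdots t_8^{-a_8}:\ g\in\bbF[z],\ \deg g<\deg\ba\big\}.\]
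Write $\be_0,\ldots,\be_8$ for the standard basis of $\bbZ^9$. The spaces $W_\ba$ increase with each coordinate of $\ba$, their union is $U\otimes A_1$, and $W_{n\be_0}=U_n$. Let $T_1$ act on $\bbZ^9$ by $t_i\ba:=\ba+\be_0-\be_i$. Then $tW_\ba=W_{t\ba}$, and the action is simply transitive on the vectors of any given degree.

We will construct homomorphisms $\varphi_\ba:L(W_\ba)\to\Gamma$ such that
\begin{itemize}
\item[(a)] $\varphi_\ba$ extends $\varphi_{\ba-\be_i}$ for $0\leq i\leq8$ whenever $\deg\ba\geq8$, and
\item[(b)] $\varphi_{t\ba}(t\cdot l)=t\varphi_\ba(l)t^{-1}$ for all $t\in T_1$ and $l\in L(W_\ba)$.
\end{itemize}

If $n=\deg\ba$ is $7$ or $8$, then $\ba=t(n\be_0)$ for a unique $t\in T_1$, and we set $\varphi_\ba(t\cdot l):=tlt^{-1}$ for $l\in L(U_n)$. Property (b) is immediate, and it reduces (a) to the case $\ba=8\be_0$. In that case (a) is trivial for $i=0$. For $i\geq1$ it is precisely~(\ref{eq:rels}), since $8\be_0-\be_i=t_i(7\be_0)$.

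Now let $n=\deg\ba\geq9$, and suppose that the maps have been constructed in lower degrees. On the polynomials of degree less than $n$, let $\lambda_0$ be the coefficient of $z^{n-1}$, and let $\lambda_i$ be evaluation at $i$ for $1\leq i\leq8$. These nine functionals are linearly independent, because the evaluations are already independent on the polynomials of degree less than $8$, where $\lambda_0$ vanishes.

Inside $W_\ba$, the subspace $W_{\ba-\be_i}$ is obtained by imposing $\lambda_i(g)=0$. For $i\neq j$, the subspace $W_{\ba-\be_i-\be_j}$ is obtained by imposing $\lambda_i(g)=\lambda_j(g)=0$. Extend the $\lambda_i$ to a basis of the dual space, take the dual basis, and tensor it with a basis of $U$. This gives a basis $B$ of $W_\ba$ with disjoint subsets $B_0,\ldots,B_8$ such that
\[W_{\ba-\be_i}=\spn(B\setminus B_i),\quad\quad W_{\ba-\be_i-\be_j}=\spn\big(B\setminus(B_i\cup B_j)\big)\quad(i\neq j).\]

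A set $J\subseteq B$ with $|J|\leq8$ misses at least one of the nine sets $B_i$. Define $\varphi_J$ to be the restriction of $\varphi_{\ba-\be_i}$ to $L_J$ for such an $i$. If $J$ misses both $B_i$ and $B_j$, then by (a) both choices agree on $L_J$ with $\varphi_{\ba-\be_i-\be_j}$. So the $\varphi_J$ are well-defined and compatible, and Proposition~\ref{prop:local} extends them to a homomorphism $\varphi_\ba$ on $L(W_\ba)$.

This map satisfies (a), because $L(W_{\ba-\be_i})$ is generated by the $L_J$ with $J\subseteq B\setminus B_i$ and $|J|\leq8$. The same argument shows that $L(W_\ba)$ is generated by its nine subgroups $L(W_{\ba-\be_i})$. Hence (b) in degree $n$ follows from (a) and from (b) in degree $n-1$. This completes the construction.

By (a), the $\varphi_\ba$ define a homomorphism on the directed union $L(U\otimes A_1)$. By (b), it extends to a homomorphism $L(U\otimes A_1)\rtimes T_1\to\Gamma$. This is a left inverse of the natural map, as one checks on $L(U_8)$ and on $T_1$, so the natural map is injective. Its image contains $L(W_\ba)$ whenever $\deg\ba=8$, and then in all higher degrees by the generation statement above. So it is also surjective. \qed

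\begin{cor}\label{cor:fp}
The group $G=L(A)\rtimes T$ is finitely presented.
\end{cor}

\textbf{Proof}\quad We first show by induction on $k$ that $L(\bbF^m\otimes A_1^{\otimes k})\rtimes T_1^k$ is finitely presented for every $m\geq1$. For $k=0$ it is finite.

For the inductive step put $U:=\bbF^m\otimes A_1^{\otimes k}$ and $H:=T_1^k$. The group $H$ acts on $L(U\otimes A_1)\rtimes T_1$, preserving $L(U_7)$ and $L(U_8)$ and fixing $T_1$ pointwise. By Proposition~\ref{prop:onevar}, the group $L(U\otimes A_1)\rtimes(H\times T_1)$ is therefore the quotient of $(L(U_8)\rtimes H)\ast T_1$ by the relations
\[t_ixt_i^{-1}=\theta_i(x)\quad\quad\forall x\in L(U_7)\rtimes H,\ 1\leq i\leq8.\]
Here $\theta_i:L(U_7)\rtimes H\to L(U_8)\rtimes H$ is the homomorphism that acts as $t_i$ on $L(U_7)$ and as the identity on $H$. By the inductive hypothesis for $7m$ and $8m$, its domain and target are finitely presented. It is enough to impose the relations for $x$ in a finite generating set, so the induction continues.

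Taking $m=1$ and $k=d$, we find that $L(A')\rtimes T'$ is finitely presented. Here $A'\subseteq A$ is obtained by inverting only the polynomials $z_l-i$ with $1\leq l\leq d$ and $1\leq i\leq8$, and $T'\leq T$ is generated by the corresponding basis elements.

Now let $g\in P_{21}\setminus\{0\}$ index one of the remaining basis elements of $T$. Multiplication by $g$ is injective on $A'$ and commutes with $T'$. It thus induces an injective endomorphism of $L(A')\rtimes T'$ that fixes $T'$ pointwise. The associated ascending HNN extension is finitely presented. Since $A'[g^{-1}]=\bigcup_kg^{-k}A'$, this extension is $L(A'[g^{-1}])\rtimes(T'\times\bbZ)$. After finitely many such steps we reach $G$. \qed

\subsection{Completion of the proof}

It remains to construct the spaces $E_n$. For a polynomial $g$, let $g_\ast$ be the linear map on $\Lambda^2A$ given by $g_\ast(v\wedge w):=gv\wedge gw$. For $n=11^j$, polynomials $g_0,\ldots,g_{j-1}\in P_{21}$ and $\omega\in\Lambda^2P_2$, define
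\[s(g_0,\ldots,g_{j-1},\omega):=g_\ast\omega,\quad\quad\hbox{where}\quad g:=\prod_{i=0}^{j-1}g_i^{11^i}.\]
Call a polynomial $g$ of this form \textbf{$n$-admissible}, and let $E_n$ be the span of all the values of $s$.

\begin{lem}\label{lem:span}
We have $\Lambda^2P_n\leq E_n\leq\Lambda^2P_{2n}$.
\end{lem}

\textbf{Proof}\quad An $n$-admissible polynomial has degree at most $20(n-1)/10=2n-2$ in each variable. This gives the second inclusion. For the first it suffices to prove that
\begin{equation}\label{eq:span}
P_n\otimes P_n\subseteq\spn\{gv\otimes gw:\ g\hbox{ is $n$-admissible},\ v,w\in P_2\}.
\end{equation}
A product of $d$ polynomials that are $n$-admissible, one in each variable, is $n$-admissible. So~(\ref{eq:span}) follows from the case $d=1$ by taking tensor products.

In that case identify $\bbF[z]\otimes\bbF[z]$ with $\bbF[X,Y]$, and put $\sigma:=X+Y$ and $\tau:=XY$. Since $X^2=\sigma X-\tau$, induction shows that $X^m$ is a linear combination of the polynomials $\sigma^k\tau^l$ and $\sigma^k\tau^lX$ with $k+l\leq m$. The same holds with $Y$ in place of $X$. A monomial $X^aY^b$ equals either $\tau^bX^{a-b}$ or $\tau^aY^{b-a}$. If $a,b<n$, it therefore lies in the span of the polynomials
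\[\sigma^k\tau^l,\quad\sigma^k\tau^lX,\quad\sigma^k\tau^lY\quad\quad\hbox{with }k,l<n.\]

It remains to show that each such $\sigma^k\tau^l$ is a linear combination of products $g(X)g(Y)$ with $g$ $n$-admissible. Let $k_i$ and $l_i$ be the digits of $k$ and $l$ in base $11$, so that
\[\sigma^k\tau^l=\prod_{i=0}^{j-1}(\sigma^{k_i}\tau^{l_i})^{11^i}.\]
The polynomial $\sigma^{k_i}\tau^{l_i}$ is symmetric and has degree at most $20$ in each of $X$ and $Y$. By polarization it is a linear combination of products $g_i(X)g_i(Y)$ with $g_i\in P_{21}$. Raising to the power $11^i$ is $\bbF$-linear, so expanding the product gives the required expression. \qed

\textbf{Proof of Theorem~\ref{thm:main2}}\quad The group $G$ is finitely presented by Corollary~\ref{cor:fp}. Choose a generating set $S$ that contains the finite group $L(P_2)$ and the basis of $T$. Let $s$ be the random vector obtained by choosing $g_0,\ldots,g_{j-1}\in P_{21}$ and $\omega\in\Lambda^2P_2$ uniformly and independently. In view of Lemma~\ref{lem:span}, only the two assertions about $s$ need checking.

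If some $g_i$ is zero then $s=0$. Otherwise multiplication by $g$ is the action of an element $t\in T$ of length at most $\sum_{i<j}11^i=(n-1)/10$. Then
\[(0,\exp(cs))=t\,(0,\exp(c\omega))\,t^{-1}\]
has length at most $2(n-1)/10+1\leq n$.

Let $\nu$ be a nonzero functional on $E_n$. The function $\nu(s(g_0,\ldots,g_{j-1},\omega))$ is not identically zero. It is linear in $\omega$, and it is a quadratic form in each $g_i$ separately, because $g_i\mapsto g_i^{11^i}$ is linear. By the Schwartz--Zippel lemma, a nonzero polynomial of degree at most two on a finite-dimensional space over $\bbF$ is nonzero on at least $9/11$ of that space. Start from a point at which our function is nonzero, and replace its $j+1$ arguments by random ones, one after another. This shows that
\[\sfP(\nu(s)\neq0)\geq\Big(\frac9{11}\Big)^{j+1}\geq\frac1{2n}.\]
\qed

\section{Embeddings of solvable groups}

We now prove Theorem~\ref{thm:lower}. It is a quantitative relative of the fact, due to Lubotzky and Weiss~\cite{LW}, that finite solvable groups of bounded derived length do not give bounded-degree expanders. In this section $\ell_1$- and $\ell_2$-norms refer to counting measure, and $\exp^{(k)}$ is the $k$-fold iterate of the real exponential function.

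\begin{lem}\label{lem:folner}
Let $\Gamma$ have generating set $S$ and derived length at most $\ell$, where $\ell\geq2$. There is $C=C(|S|,\ell)$ such that for each integer $n\geq2$ there is a probability measure $\mu_n$ on $\Gamma$, supported on elements of length at most $\exp^{(\ell-2)}(n^C)$, with $\|s\mu_n-\mu_n\|_1\leq2\ell/n$ for all $s\in S$.
\end{lem}

\textbf{Proof}\quad Let $\Gamma_j$ be the quotient of $\Gamma$ by the $j$-th term of its derived series, so that $\Gamma_0$ is trivial and $\Gamma_\ell=\Gamma$. We construct probability measures $\nu_j$ on $\Gamma_j$ with $\|s\nu_j-\nu_j\|_1\leq2j/n$ for all $s\in S$. Let $N_j$ be the size of the support of $\nu_j$, and let $R_j$ be the greatest length of an element of that support. We begin with $N_0=1$ and $R_0=0$.

Given $\nu_j$, choose a length-preserving section $\sigma:\Gamma_j\to\Gamma_{j+1}$. For $x$ in the support of $\nu_j$ and $s\in S$, the element
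\[c(x,s):=\sigma(sx)^{-1}s\sigma(x)\]
has length at most $2R_j+2$ and lies in the abelian kernel of $\Gamma_{j+1}\to\Gamma_j$. Let $\lambda$ be the law of $\prod_{x,s}c(x,s)^{k(x,s)}$, where the exponents are independent and uniform in $\{1,\ldots,n\}$. Then $\|c(x,s)\lambda-\lambda\|_1\leq2/n$. Put
\[\nu_{j+1}:=\sum_x\nu_j(x)\,\sigma(x)\lambda.\]
Since $s\sigma(x)\lambda=\sigma(sx)c(x,s)\lambda$, we have
\[\|s\nu_{j+1}-\nu_{j+1}\|_1\leq\|s\nu_j-\nu_j\|_1+2/n.\]
Also
\[N_{j+1}\leq N_jn^{|S|N_j}\quad\quad\hbox{and}\quad\quad R_{j+1}\leq R_j+n|S|N_j(2R_j+2).\]
Thus $N_1$, $R_1$ and $R_2$ are bounded by powers of $n$. By induction, for $2\leq j\leq\ell$ we have $N_j\leq\exp^{(j-1)}(n^{C_j})$ and $R_j\leq\exp^{(j-2)}(n^{C_j})$, with $C_j$ depending only on $|S|$ and $j$. Take $\mu_n:=\nu_\ell$. \qed

\textbf{Proof of Theorem~\ref{thm:lower}}\quad A separable Hilbert space embeds isometrically into every $L_p$, so it suffices to treat $p=2$. Define a map into a Hilbert sum of copies of $\ell_2(\Gamma)$ by
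\[f(g):=\delta_g\oplus\bigoplus_{i\geq1}2^i\big(\sqrt{g\mu_{16^i}}-\sqrt{\mu_{16^i}}\big).\]
Since $|\sqrt a-\sqrt b|^2\leq|a-b|$, for $s\in S$ we have
\[\|f(gs)-f(g)\|^2\leq2+\sum_{i\geq1}4^i\cdot2\ell\cdot16^{-i}<\infty.\]
So $f$ is well-defined and Lipschitz. Its first coordinate shows that it is injective and that $\comp_f(1)\geq\sqrt2$.

If $\rho(g,h)>2\exp^{(\ell-2)}(16^{Ci})$, then $g\mu_{16^i}$ and $h\mu_{16^i}$ have disjoint supports, and so $\|f(g)-f(h)\|\geq2^i$. For large $r$, take the largest $i$ with $2\exp^{(\ell-2)}(16^{Ci})<r$. This gives the theorem for any $c<1/(4C)$. \qed

\section{Further questions}

The two bounds in Theorem~\ref{thm:main} are far apart. One source of the loss is the factor $\kappa$ that Proposition~\ref{prop:tensor} charges for each tensor factor. We do not know whether the generating sets of Lemma~\ref{lem:spinor} satisfy a dimension-free inequality of the same kind.

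\textbf{Question}\quad Is the compression of the groups of Theorem~\ref{thm:main} into each Banach space of nontrivial type bounded by some power of $\log r$?

Theorems~\ref{thm:metab} and~\ref{thm:main} show that Theorem~\ref{thm:lower} is sharp for $\ell=2$ and $\ell=3$, even among finitely presented groups. For larger $\ell$ it is natural to apply the construction $L$ again, to the vector space $M(A)$. We have not proved that the resulting groups are finitely presented or that they have the necessary expansion.

\textbf{Question}\quad Given $\ell\geq4$ and $\eps>0$, is there a finitely presented $\ell$-step solvable group all of whose Lipschitz maps into Hilbert space have compression $\mathrm{O}((\log^{(\ell-2)}r)^\eps)$?

\parskip 0pt

\end{document}
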